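\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathscr H}
\newcommand{\GG}{\mathscr G}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathsf k}
\DeclareMathOperator{\dist}{dist}

\title{Sharp Stability of Global Compactness on All Carnot Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we find the optimal quantitative form of Struwe's global compactness theorem on an arbitrary Carnot group $G$ of homogeneous dimension $Q\ge3$. In this generality the positive solutions (bubbles) of the Yamabe equation are not explicit, and are not known to be unique or nondegenerate. For nonnegative $u$ with energy at most $E$, and $\Gamma=\|\Delta_Gu+u^{\frac{Q+2}{Q-2}}\|_{\mathscr D^{-1}}$, we prove
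\[
\dist\big(u,\{\text{sums of bubbles}\}\big)\lesssim
\begin{cases}
\Gamma, & \mbox{if } Q<6,\\
\Gamma(1+|\log\Gamma|)^{\frac12}, & \mbox{if } Q=6,\\
\Gamma^{\frac{Q+2}{2(Q-2)}}, & \mbox{if } Q>6,
\end{cases}
\]
when all bubbles with energy at most $E$ are integrable. Otherwise the optimal bound is $\Gamma^\theta$ with a rational $\theta\in(0,\frac12]$. The same dichotomy holds in every fractional order and for general homogeneous kernels, and in this larger class both cases occur. As an application, we show that on every Carnot group each nonnegative finite-energy solution of the critical fast diffusion equation has a single bubble as its extinction profile.
\end{abstract}

\section{Introduction}

\textbf{Notations}: We write $A\lesssim B$ if $A\le CB$, and $A=O(B)$ if $|A|\le CB$. We write $A\approx B$ if $A\lesssim B\lesssim A$. Along a sequence these relations are meant for all large $k$, with $C$ independent of $k$. To prove such a relation one may always pass to a subsequence. We put $u_\pm=\max\{\pm u,0\}$, and integrals without a domain are over $G$. For $0<s<Q/2$ we set
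\[
a=Q-2s,\qquad p=\frac{Q+2s}{Q-2s},\qquad q=p+1=\frac{2Q}{a},\qquad q'=\frac qp,
\]
\[
\zeta(t)=
\begin{cases}
t, & \mbox{if } Q<6s,\\
t(1+|\log t|)^{1/2}, & \mbox{if } Q=6s,\\
t^{p/2}, & \mbox{if } Q>6s.
\end{cases}
\]

\subsection{Motivation}
Bianchi and Egnell \cite{BE} showed that the deficit in the Sobolev inequality controls the squared distance to the extremals. For the Yamabe equation $-\Delta u=u^{\frac{n+2}{n-2}}$, stability must allow for several bubbles. By Struwe's theorem \cite{St}, a nonnegative almost solution with bounded energy is close to a sum of weakly interacting Aubin--Talenti bubbles.

The rate was found by Ciraolo, Figalli and Maggi \cite{CFM} for one bubble. For several bubbles it is due to Figalli and Glaudo \cite{FG} when $3\le n\le5$, and to Deng, Sun and Wei \cite{DSW} when $n\ge6$. Fractional orders on $\R^n$ were treated by Aryan \cite{Ar} and by Chen, Kim and Wei \cite{CKW}. Chen, Fan and Liao \cite{CFL} then settled the case of the Heisenberg group. For $s=1$ these results read as follows.

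\begin{theorem}[\cite{FG,DSW,CFL}]\label{known}
Let $G$ be $\R^n$, $n\ge3$, or a Heisenberg group. For nonnegative $u$ in a bounded subset of the energy space $\mathscr D^1$, the distance from $u$ to the sums of bubbles is $O\big(\zeta(\|\Delta_Gu+u^p\|_{\mathscr D^{-1}})\big)$. This rate is optimal.
\end{theorem}

The proofs start from a complete list of the bubbles and of the solutions of the linearized equation. On the Heisenberg group these lists come from Jerison and Lee \cite{JL} and from Malchiodi and Uguzzoni \cite{MU}. On groups of Heisenberg type, Yang \cite{Ya} recently proved that the explicit bubble is nondegenerate and obtained the estimate near one such bubble.

On a general Carnot group bubbles exist \cite{GV}, but there is no formula, no uniqueness theorem and no nondegeneracy theorem. It is therefore natural to ask whether quantitative global compactness depends on the special geometry in Theorem \ref{known}, and what the correct rate is without it.

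\subsection{Our results}
Let $G$ be a Carnot group with identity $0$, dilations $\delta_\lambda$ and homogeneous dimension $Q$. Let $|x|$ be the Carnot--Carath\'eodory distance from $0$ to $x$, and let $B_r(y)=\{x:|y^{-1}x|<r\}$ and $B_r=B_r(0)$. We use the sub-Laplacian only through its fundamental solution, so we work in the following generality.

\begin{definition}
A continuous function $\kk:G\setminus\{0\}\to(0,\infty)$ is an \emph{admissible kernel} of order $2s\in(0,Q)$ if
\[
\kk(x^{-1})=\kk(x),\qquad \kk(\delta_\lambda x)=\lambda^{-a}\kk(x),
\]
and the operator $Kf(x)=\int\kk(y^{-1}x)f(y)\,dy$ satisfies $\int fKf\ge0$ for all $f\in C_c(G)$.
\end{definition}

Examples are the kernels of $(-\Delta_G)^{-s}$ on any Carnot group \cite{Fo}, and the kernels of Frank and Lieb \cite{FL} on the Heisenberg group. Since $\kk\approx|x|^{-a}$, the Hardy--Littlewood--Sobolev inequality \cite{FS} gives
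\begin{equation}\label{HLS}
\|Kf\|_r\lesssim\|f\|_t,\qquad \frac1r=\frac1t-\frac{2s}Q,\quad 1<t<\frac Q{2s}.
\end{equation}
Let $\HH$ be the completion of $K(L^{q'})$ for the inner product $(Kf,Kh)=\int fKh$, and let $\|\cdot\|$ be its norm. Then $\HH$ embeds in $L^q$, and $(u,Kf)=\int uf$. Put
\[
I(u)=\frac12\|u\|^2-\frac1q\int u_+^q,\qquad \nabla I(u)=u-K(u_+^p),\qquad \Gamma(u)=\|\nabla I(u)\|.
\]
The map $\nabla I$ is Lipschitz on bounded sets. The main case is $K=(-\Delta_G)^{-1}$. There $\HH$ is the Folland--Stein space $\mathscr D^1$, with $\|u\|=\|\nabla_Gu\|_2$, and $\Gamma(u)=\|\Delta_Gu+u^p\|_{\mathscr D^{-1}}$ for $u\ge0$.

The norm, $I$ and $\Gamma$ are invariant under the group $\GG$ of transformations
\[
\g_{\lambda,y}u(x)=\lambda^{a/2}u\big(\delta_\lambda(y^{-1}x)\big),\qquad\lambda>0,\ y\in G.
\]

\begin{definition}
A \emph{bubble} is a nonzero $W\in\HH$ with $\Gamma(W)=0$. Thus $W>0$ and $W=K(W^p)$. We call $\|W\|^2$ its energy. A bubble is \emph{integrable} if every solution $\phi\in\HH$ of $\phi=pK(W^{p-1}\phi)$ is the velocity at $W$ of a $C^1$ curve of bubbles in $\HH$.
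\end{definition}

Let $\mathscr B_E$ be the set of bubbles with energy at most $E$. Let $\mathscr M$ be the set of all finite sums of bubbles, including $0$. Our main theorem makes no assumption on the bubbles.

\begin{theorem}\label{main}
Let $\kk$ be an admissible kernel on a Carnot group $G$, and let $E>0$.

\emph{(a)} The set $\mathscr B_E$ is compact in $\HH$ modulo $\GG$, and the energy takes finitely many values on it.

\emph{(b)} There are $C>0$ and $\vartheta\in(0,1]$ such that, for every nonnegative $u\in\HH$ with $\|u\|^2\le E$, one can find bubbles $W_1,\dots,W_m$, $m\ge0$, with
\begin{equation}\label{mainest}
\Big\|u-\sum_{i=1}^mW_i\Big\|\le C\,\omega(\Gamma(u)),\qquad \sum_{i\ne j}\int W_i^pW_j\le C\,\Gamma(u),
\end{equation}
\begin{equation}\label{mainen}
I(u)\le\sum_{i=1}^mI(W_i)+C\,\Gamma(u)^{1+\vartheta}.
\end{equation}
The modulus $\omega$ depends only on $G$, $\kk$ and $E$, as follows.
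\begin{enumerate}
\item[\emph{(i)}] If every bubble in $\mathscr B_E$ is integrable, then $\omega=\zeta$.
\item[\emph{(ii)}] Otherwise $\omega(t)=t^\theta$ for a rational number $\theta\in(0,\frac12]$.
\end{enumerate}
\end{theorem}

\begin{remark}
Nondegenerate bubbles are integrable. Hence case (i) contains the estimate in Theorem \ref{known} and its fractional version in \cite{CKW}. By the classifications in \cite{IMV,Lin} and the nondegeneracy in \cite{Ya}, case (i) also holds for the sub-Laplacians of the quaternionic and octonionic Heisenberg groups.
\end{remark}

\begin{remark}
Several ingredients come from earlier work. Lemma \ref{linear} adapts the weak-limit argument of \cite{CFL}. Testing with the dilation of a most concentrated bubble goes back to Bahri \cite{Ba} and is used in \cite{FG,DSW,CFL}. The analytic reduction is due to Simon \cite{Si}. For the Yamabe functional it was used near minimizers in \cite{ENS}, and for the regular part of a configuration with explicit bubbles in \cite{Br,JXZ}.

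Here we apply the reduction to each bubble. This replaces the bubbles by approximate solutions, whose errors may be much larger than their interactions. The main observation is that these errors vanish exactly in the dilation direction (Lemma \ref{chart}(c)), while the interaction in that direction has a sign. Degeneracy and interaction can then be estimated separately, with no loss.
\end{remark}

As an application, we consider the critical fast diffusion equation, which is the Yamabe flow of $G$:
\begin{equation}\label{fde}
\partial_t(u^p)=\Delta_Gu,\qquad u(0)=u_0,\qquad p=\frac{Q+2}{Q-2}.
\end{equation}
On $\R^n$, del Pino and S\'aez \cite{DS} found the extinction profile of fast decaying solutions, and rates were derived from stability estimates in \cite{CFM,FG}. We use the usual semigroup solution, recalled in Section \ref{secflow}.

\begin{theorem}\label{flow}
Let $G$ be any Carnot group with $Q\ge3$, and let $0\le u_0\in L^{2Q/(Q-2)}$, $u_0\ne0$. The solution of \eqref{fde} vanishes at a finite time $T$. There are a bubble $W$ and $\kappa>0$ such that
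\[
\Big\|\Big(\frac{4(T-t)}{Q+2}\Big)^{-\frac{Q-2}4}u(t)-W\Big\|_{\mathscr D^1}\lesssim|\log(T-t)|^{-\kappa}\qquad\text{as }t\uparrow T.
\]
If $W$ is integrable, the right-hand side can be replaced by $(T-t)^\kappa$.
\end{theorem}

Finally, we show that Theorem \ref{main} is sharp for every group and every kernel. Let $E_0$ be the least energy of a bubble.

\begin{theorem}\label{sharp}
Suppose that $E>2E_0$ and that $E$ is not the energy of a bubble. In both cases of Theorem \ref{main},
\[
\sup\big\{\dist(u,\mathscr M):\ u\ge0,\ \|u\|^2\le E,\ \Gamma(u)\le t\big\}\approx\omega(t)\qquad\text{as }t\downarrow0.
\]
\end{theorem}

In particular, the rate $\zeta$ holds if and only if all bubbles in $\mathscr B_E$ are integrable. The second case cannot be removed from Theorem \ref{main}.

\begin{theorem}\label{example}
Let $n\ge2$ and $0<s<n/2$. There are $t>0$ and $A\in SL_n(\R)$ such that the admissible kernel $t|x|^{2s-n}+|A^{-1}x|^{2s-n}$ on $\R^n$ has a bubble that is not integrable.
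\end{theorem}

\begin{remark}
We do not decide whether case (ii) occurs for a sub-Laplacian. The constants in Theorem \ref{main} come from compactness and are not explicit.
\end{remark}

\section{Preliminaries}

\subsection{Basic properties of bubbles}
Set $U(x)=(1+|x|)^{-a}$. This is only a weight, not a solution. For $\g=\g_{\lambda,y}$, put $\g^\sharp=\lambda^{2s}\g$. Then
\[
(\g u)^p=\g^\sharp(u^p),\qquad K\g^\sharp=\g K,\qquad\int\g u\;\g^\sharp f=\int uf.
\]
For $\g_i=\g_{\lambda_i,y_i}$, $1\le i\le m$, define
\[
\eta_{ij}=\Big(\sqrt{\lambda_i/\lambda_j}+\sqrt{\lambda_j/\lambda_i}+\sqrt{\lambda_i\lambda_j}\,|y_i^{-1}y_j|\Big)^{-a},\qquad\eta=\max_{i\ne j}\eta_{ij},
\]
with $\eta=0$ if $m\le1$. The number $\eta_{ij}$ depends only on $\g_i^{-1}\g_j$. It tends to $0$ exactly when $\g_i^{-1}\g_j$ leaves every compact subset of $\GG$. In that case $\g_i^{-1}\g_j\phi\rightharpoonup0$ for each $\phi\in\HH$.

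The weakly singular operator $1_{B_R}K1_{B_R}$ is compact on $L^2$, so the restriction $\HH\to L^2(B_R)$ is compact. Since $U^{p-1}\in L^{Q/2s}$, it follows that
\begin{equation}\label{cpt}
\HH\to L^2(U^{p-1}dx)\quad\text{is compact}.
\end{equation}

The next two lemmas are of a standard kind; see \cite{St} for the first and \cite{GLV} for related decay estimates. We prove them for general kernels in the Appendix.

\begin{lemma}\label{struwe}
Let $u_k$ be bounded in $\HH$, with $\Gamma(u_k)\to0$. Along a subsequence there are bubbles $W_1,\dots,W_m$, $m\ge0$, and $\g_i=\g_i^{(k)}\in\GG$ such that
\[
\eta\to0,\qquad\Big\|u_k-\sum_i\g_iW_i\Big\|\to0,\qquad\|u_k\|^2\to\sum_i\|W_i\|^2.
\]
\end{lemma}

In particular bubbles exist. Indeed, the lemma applies to suitable multiples of a minimizing sequence for $\|u\|^2/\|u_+\|_q^2$, chosen by Ekeland's principle.

Let $X$ be the Banach space of continuous functions $\phi$ for which $\ell(\phi)=\lim_{x\to\infty}\phi(x)/\kk(x)$ exists in $\R$, with norm $\sup|\phi|/U$. Let $Y=U^pL^\infty\subset L^{q'}$.

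\begin{lemma}\label{decay}
The operator $K:Y\to X$ is compact, and $\ell(Kf)=\int f$. Every bubble satisfies $W\in X$ and $W\approx U$.
\end{lemma}

For $0\le w\in L^q$, put $L_w\phi=\phi-pK(w^{p-1}\phi)$. This operator is self-adjoint on $\HH$. If $W$ is a bubble, then $L_W$ is a compact perturbation of the identity on both $\HH$ and $X$.

We call $\psi\in C_c^\infty(G;\R^d)$ a \emph{slice} at $W$ if
\begin{equation}\label{border}
(\phi,\gamma)\longmapsto\Big(L_W\phi-K(\gamma\cdot\psi),\ \int\phi\psi\Big)
\end{equation}
is injective on $\HH\times\R^d$. We call $\psi$ \emph{minimal} if $\phi\mapsto\int\phi\psi$ is an isomorphism from $\ker L_W$ onto $\R^d$. Minimal $\psi$ exist. They are slices, because pairing $L_W\phi=K(\gamma\cdot\psi)$ with $\ker L_W$ gives $\gamma=0$.

Fix a slice. By the Fredholm alternative, \eqref{border} is invertible on $\HH\times\R^d$. It is also invertible on $X\times\R^d$, since any element of its kernel there has $\phi\in K(Y)\subset\HH$.

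Division by $W$ identifies $X$ with the Banach algebra $C(G\cup\{\infty\})$. Hence $w\mapsto w^p$ is analytic from a neighbourhood of $W$ in $X$ to $Y$. Consequently
\[
\Psi(w,\gamma)=\Big(w-K(w^p)-K(\gamma\cdot\psi),\ \int(w-W)\psi\Big)
\]
is an analytic diffeomorphism near $(W,0)$ in $X\times\R^d$. The \emph{chart} at $W$ is $(w(z),c(z))=\Psi^{-1}(0,z)$, for $z$ in a small closed ball of $\R^d$. Thus
\begin{equation}\label{charteq}
w(z)-K(w(z)^p)=K(c(z)\cdot\psi),\qquad\int(w(z)-W)\psi=z,\qquad w(z)\approx U.
\end{equation}
By this equation, $w$ is also analytic with values in $\HH$. Put $F(z)=I(w(z))$, and let $\partial_b$ denote the derivative in the direction $b\in\R^d$.

\begin{lemma}\label{chart}
If the ball is small enough, the following statements hold.

\emph{(a)} $\nabla F=c$, and $|F(z)-F(0)|\lesssim|c(z)|^{1+\vartheta}$ for some $\vartheta\in(0,1]$.

\emph{(b)} The function $\phi=\partial_bw(z)$ satisfies
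\[
|\phi|\lesssim|b|U,\qquad\int\phi\psi=b,\qquad L_{w(z)}\phi=K(\partial_bc(z)\cdot\psi).
\]

\emph{(c)} There is a continuous vector field $b(z)$ with $b(z)\cdot c(z)=0$. Moreover, $Z=\partial_{b(0)}w(0)$ satisfies $L_WZ=0$ and $\ell(Z+\frac a2W)=0$.

\emph{(d)} If $c(z^*)=0$, then $\psi$ is a slice at the bubble $w(z^*)$, with chart $w(z^*+\cdot)$.
\end{lemma}

\begin{proof}
Differentiating \eqref{charteq} gives (b). Then $\partial_bF=c\cdot\int\psi\,\partial_bw=c\cdot b$. The inequality in (a) is the \L ojasiewicz gradient inequality for the analytic function $F$; see \cite{BM}. Statement (d) holds because invertibility of \eqref{border} is an open condition and $\Psi$ is locally injective.

For (c), write $\g_\lambda=\g_{\lambda,0}$, $w=w(z)$ and $c=c(z)$. The curve $\lambda\mapsto\g_\lambda w$ is continuous in $X$, and
\[
\Psi(\g_\lambda w,c)=\Big(K\big(c\cdot(\g_\lambda^\sharp\psi-\psi)\big),\ \int w\,\g_{1/\lambda}^\sharp\psi-\int W\psi\Big).
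\]
The right-hand side is smooth in $\lambda$, since $\psi\in C_c^\infty$. Hence $\g_\lambda w$ is smooth in $X$ near $\lambda=1$. It is also smooth in $\HH$, because $\g_\lambda w=K((\g_\lambda w)^p+c\cdot\g_\lambda^\sharp\psi)$. Define
\[
b(z)=\partial_\lambda\big|_{\lambda=1}\int\psi\,\g_\lambda w(z)=\int w(z)\,\partial_\lambda\big|_{\lambda=1}\g_{1/\lambda}^\sharp\psi.
\]
The invariance of $I$ gives $0=\partial_\lambda|_{\lambda=1}I(\g_\lambda w)=c(z)\cdot b(z)$.

For $z=0$, the curve $\g_\lambda W$ lies in the chart, so $Z=\partial_\lambda|_{\lambda=1}\g_\lambda W$. It remains to differentiate the identities $\g_\lambda W=K((\g_\lambda W)^p)$ and $\ell(\g_\lambda W)=\lambda^{-a/2}\ell(W)$.
\end{proof}

\subsection{Interaction between bubbles}
Write $U_i=\g_iU$. Let $M_1(x)\ge M_2(x)$ be the two largest of the numbers $U_i(x)$, with $M_2=0$ if $m=1$. The following estimates are proved in the Appendix.

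\begin{lemma}\label{inter}
For $0<\beta<q/2$ and $i\ne j$,
\[
\int M_1^{q-\beta}M_2^\beta\lesssim\eta^\beta,\qquad\|K(M_1^{p-1}M_2)\|\lesssim\zeta(\eta),\qquad\int U_i^pU_j\approx\eta_{ij}.
\]
If $\lambda_j\le\lambda_i$, then $\g_i^{-1}U_j\le C_R\,\eta_{ij}$ on $B_R$.
\end{lemma}

Taking $1<\beta<\min\{2,q/2\}$, and noting that $q/2<p$, we obtain
\begin{equation}\label{small}
\int\big(M_1^{p-1}M_2^2+M_1M_2^p\big)+\zeta(\eta)^2=o(\eta)\qquad\text{as }\eta\to0.
\end{equation}
The sign of the interaction depends only on the behaviour of $Z$ at infinity.

\begin{lemma}\label{sign}
Let $W_i,W_j$ be fixed bubbles, and let $Z_i$ be as in Lemma \ref{chart}\emph{(c)}. If $\lambda_j\le\lambda_i$ and $\eta_{ij}\to0$, then $-(\g_iZ_i,\g_jW_j)\approx\eta_{ij}$.
\end{lemma}

\begin{proof}
We may assume $\g_i=\mathrm{id}$. Given $\epsilon>0$, there is $R$ with $|Z_i+\frac a2W_i|\le\epsilon U+C1_{B_R}$. By Lemma \ref{inter},
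\[
\big|(Z_i+\tfrac a2W_i,\g_jW_j)\big|=\Big|\int(Z_i+\tfrac a2W_i)(\g_jW_j)^p\Big|\le C\epsilon\,\eta_{ij}+C_R\,\eta_{ij}^p.
\]
So the left-hand side is $o(\eta_{ij})$, whereas $(W_i,\g_jW_j)=\int W_i^p\,\g_jW_j\approx\eta_{ij}$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Sketch of the proof}\label{setting}
Fix bubbles $W_1,\dots,W_m$ with slices $\psi_i$, charts $(w_i,c_i)$ and reduced functions $F_i$. Consider sequences $u=u_k\in\HH$ and $\g_i=\g_i^{(k)}$ such that
\begin{equation}\label{near}
\eta\to0,\qquad\Big\|u-\sum_i\g_iW_i\Big\|\to0.
\end{equation}
We omit the index $k$. For parameters $z_1,\dots,z_m$, put
\[
v_i=\g_iw_i(z_i),\qquad\chi_i=\g_i^\sharp\psi_i,\qquad\sigma=\sum_iv_i,\qquad\rho=u-\sigma.
\]
Then $v_i\approx U_i$ and $|\chi_i|\lesssim U_i^p$. We choose the $z_i$ so that
\begin{equation}\label{orth}
\int\rho\chi_i=0,\qquad1\le i\le m.
\end{equation}
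This system reads $z_i=\int(u-\g_iW_i-\sum_{j\ne i}v_j)\chi_i$. By \eqref{near} and Lemma \ref{inter}, its right-hand side tends to $0$ uniformly in the parameters. Brouwer's theorem gives a solution with $z_i\to0$, and hence $\|\rho\|\to0$.

Write $c_i=c_i(z_i)$ and $h=\nabla I(u)$. Subtracting the equations \eqref{charteq} yields
\begin{equation}\label{key}
L_\sigma\rho+\sum_iK(c_i\cdot\chi_i)=h+Kf+KN(\rho),
\end{equation}
where
\[
f=\sigma^p-\sum_iv_i^p,\qquad N(\rho)=(\sigma+\rho)_+^p-\sigma^p-p\sigma^{p-1}\rho.
\]
We have $0\le f\lesssim M_1^{p-1}M_2$. Lemma \ref{inter} and Taylor's formula therefore give
\begin{equation}\label{errors}
\|Kf\|\lesssim\zeta(\eta),\qquad\|KN(\rho)\|\lesssim\|\rho\|^{\min\{p,2\}}.
\end{equation}
In particular $\Gamma(u)\to0$. The theorem will follow from the next proposition, which is proved in Sections \ref{first} and \ref{second}.

\begin{proposition}\label{decouple}
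Under \eqref{near} and \eqref{orth},
\[
\eta+\sum_i|c_i(z_i)|\lesssim\Gamma(u),\qquad\|\rho\|\lesssim\zeta(\Gamma(u)),\qquad I(u)\le\sum_iF_i(z_i)+O(\Gamma(u)^2).
\]
\end{proposition}

Taking $m=1$ and $\Gamma(u)=0$, we see that
\begin{equation}\label{inchart}
\text{every bubble close to $W$ in $\HH$ equals $w(z)$, with $z$ small and $c(z)=0$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: compactness.} Apply Lemma \ref{struwe} to a sequence $u_k$ in $\mathscr B_E$. We have $m\ge1$, since $\|u_k\|^2=\int u_k^q\lesssim\|u_k\|^q$. Proposition \ref{decouple} gives $\eta=0$, so $m=1$. It also gives $\rho=0$ and $c_1(z_1)=0$. Thus $\g_1^{-1}u_k\to W_1$, and Lemma \ref{chart}(a) shows that $I(u_k)=I(W_1)$ for large $k$. Since $I(W)=\frac sQ\|W\|^2$ for bubbles, this proves (a).

\emph{Step 2: integrability.} Take a minimal slice at a bubble $W$. By Lemma \ref{chart}(b), $Dc(0)=0$ and the functions $\partial_bw(0)$ fill $\ker L_W$. Hence $W$ is integrable if $c\equiv0$.

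Suppose that $c\not\equiv0$. Its lowest nonzero homogeneous term has degree at least $2$. Choose $b$ at which this term does not vanish. Then $c$ has no zeros in a small open cone around $b$, near its vertex. So, as $\tau\downarrow0$,
\begin{equation}\label{cone}
\dist(\tau b,\{c=0\})\gtrsim\tau,\qquad|c(\tau b)|\lesssim\tau^2.
\end{equation}
By \eqref{inchart}, no curve of bubbles has velocity $\partial_bw(0)$ at $W$. Thus $W$ is integrable if and only if $c\equiv0$.

\emph{Step 3: the modulus.} At each $W\in\mathscr B_E$, take a minimal slice and a ball $|z|\le2r$ on which Lemma \ref{chart} holds. If $\|W\|^2<E$, we also require $\|w(z)\|^2\le E$ on this ball. By (a) and \eqref{inchart}, there are finitely many of these charts $(w^\nu,c^\nu)$ such that every element of $\mathscr B_E$ has the form
\[
\g w^\nu(z),\qquad \g\in\GG,\quad|z|<r_\nu,\quad c^\nu(z)=0.
\]
In case (ii) we include a chart centred at a bubble that is not integrable. Put
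\[
\mathcal Z^\nu=\{|z|\le2r_\nu:c^\nu(z)=0\},\qquad
\Theta(t)=\max_\nu\max\big\{\dist(z,\mathcal Z^\nu):|z|\le r_\nu,\ |c^\nu(z)|\le t\big\}.
\]
In case (i), $\Theta\equiv0$, and we set $\omega=\zeta$.

In case (ii), $\Theta$ is globally subanalytic and tends to $0$ with $t$. By \eqref{cone}, $\Theta(t)\gtrsim t^{1/2}$. A globally subanalytic function of one variable that is positive for small $t>0$ is asymptotic to a multiple of a rational power of $t$; see \cite{DM}. Hence $\Theta(t)\approx t^\theta$ with $\theta\in\mathbb Q\cap(0,\frac12]$, and we set $\omega(t)=t^\theta$.

In both cases $\zeta+\Theta\lesssim\omega$ near $0$, because $p/2>1/2$. Let $\vartheta$ be the least exponent in Lemma \ref{chart}(a) among the chosen charts.

\emph{Step 4: the estimates.} Suppose that for each $k$ there is $u_k$ for which (b) fails with $C=k$. The choice $m=0$ shows that $\Gamma(u_k)\to0$. Apply Lemma \ref{struwe}. After changing the $\g_i$, each profile has the form $w^{\nu_i}(z_i^*)$ with $|z_i^*|<r_{\nu_i}$.

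By Lemma \ref{chart}(d), Proposition \ref{decouple} applies in these charts. It gives points $z_i\to z_i^*$ with $|c^{\nu_i}(z_i)|\le C\Gamma(u_k)$. Let $\hat z_i$ be a point of $\mathcal Z^{\nu_i}$ nearest to $z_i$. The bubbles $\widehat W_i=\g_iw^{\nu_i}(\hat z_i)$ satisfy
\[
\Big\|u_k-\sum_i\widehat W_i\Big\|\lesssim\zeta(\Gamma(u_k))+\Theta(C\Gamma(u_k)),\qquad\int\widehat W_i^p\widehat W_j\lesssim\eta\lesssim\Gamma(u_k)\quad(i\ne j).
\]
Lemma \ref{chart}(a) gives $|F^{\nu_i}(z_i)-I(\widehat W_i)|\lesssim\Gamma(u_k)^{1+\vartheta}$. So \eqref{mainest} and \eqref{mainen} hold along a subsequence with a fixed constant, which is a contradiction.
\end{proof}

\subsection{The first missing estimate}\label{first}

\begin{lemma}\label{linear}
For all $\phi\in\HH$ with $\int\phi\chi_i=0$, $1\le i\le m$, and all vectors $\gamma_i$,
\[
\|\phi\|+\sum_i|\gamma_i|\lesssim\Big\|L_\sigma\phi-\sum_iK(\gamma_i\cdot\chi_i)\Big\|.
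\]
\end{lemma}

\begin{proof}
If not, along a subsequence the left-hand side equals $1$ and the right-hand side tends to $0$. We may assume that $\gamma_i\to\bar\gamma_i$, and that $\g_i^{-1}\phi\to\phi_i$ weakly and almost everywhere.

For $j\ne i$, the nonnegative functions $\g_i^{-1}v_j$ tend weakly to $0$, and hence tend to $0$ in $L^1_{\rm loc}$. So we may also assume that $\g_i^{-1}\sigma\to W_i$ almost everywhere. It follows that
\[
(\g_i^{-1}\sigma)^{p-1}\g_i^{-1}\phi\rightharpoonup W_i^{p-1}\phi_i\quad\text{in }L^{q'}.
\]
Moreover, $\g_i^{-1}K(\gamma_j\cdot\chi_j)\rightharpoonup0$ for $j\ne i$. Applying $\g_i^{-1}$ and passing to the limit, we obtain
\[
L_{W_i}\phi_i=K(\bar\gamma_i\cdot\psi_i),\qquad\int\phi_i\psi_i=0.
\]
Since $\psi_i$ is a slice, $\phi_i=0$ and $\bar\gamma_i=0$. Pairing with $\phi$ and using \eqref{cpt} now gives
\[
\|\phi\|^2=p\int\sigma^{p-1}\phi^2+o(1)\lesssim\sum_i\int U^{p-1}(\g_i^{-1}\phi)^2+o(1)\to0.
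\]
This contradicts the normalization.
\end{proof}

Apply the lemma to \eqref{key}, and absorb $KN(\rho)$ using \eqref{errors}. The result is
\begin{equation}\label{rough}
\|\rho\|\lesssim\Gamma(u)+\zeta(\eta),\qquad\text{and hence}\qquad\|\rho\|^2=O(\Gamma(u)^2)+o(\eta).
\end{equation}

\subsection{The second missing estimate}\label{second}

\begin{lemma}\label{proj}
Let $b$ be a bounded sequence of vectors, and let $\phi=\g_i\,\partial_bw_i(z_i)$. Then
\begin{equation}\label{projeq}
b\cdot c_i=(h,\phi)+p\sum_{j\ne i}\int v_i^{p-1}\phi\,v_j+O(\|\rho\|^2)+o(\eta).
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{chart}(b) and \eqref{orth} give
\[
|\phi|\lesssim v_i,\qquad\int\phi\chi_i=b,\qquad(\rho,\phi)=p\int v_i^{p-1}\rho\phi.
\]
For $j\ne i$ we have $c_j\cdot\int\phi\chi_j=o(\eta)$, because $c_j\to0$. Pairing \eqref{key} with $\phi$, we get
\[
b\cdot c_i=(h,\phi)+p\sum_{j\ne i}\int v_i^{p-1}\phi\,v_j+\int\mathcal R\phi+o(\eta),
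\]
where $\mathcal R=u_+^p-\sum_jv_j^p-pv_i^{p-1}(u-v_i)$.

Let $t_1\ge t_2$ be the two largest of the numbers $v_j(x)$, so that $t_l\approx M_l$. We claim that
\begin{equation}\label{point}
v_i|\mathcal R|\lesssim t_1^{p-1}t_2^2+t_1t_2^p+t_1^{p-1}\rho^2+|\rho|^q.
\end{equation}
If $|\rho|\ge t_1/2$, the left-hand side is $O(|\rho|^q)$. Otherwise $u\approx t_1$ and $|u-t_1|\lesssim t_2+|\rho|$, and there are two cases.
\begin{itemize}
\item If $v_i=t_1$, Taylor's formula gives $|\mathcal R|\lesssim t_1^{p-2}(t_2+|\rho|)^2+t_2^p$.
\item If $v_i\le t_2$, the mean value theorem gives $|\mathcal R|\lesssim t_1^{p-1}(t_2+|\rho|)+t_2^{p-1}t_1$.
\end{itemize}
Each bound implies \eqref{point}. By \eqref{small} and H\"older's inequality, $\int\mathcal R\phi=O(\|\rho\|^2)+o(\eta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decouple}]
We first show that $\eta\lesssim\Gamma(u)$. We may assume that $m\ge2$, that the order of the $\lambda_i$ is fixed, and that all ratios $\eta_{ij}/\eta$ converge. Call a pair \emph{dominant} if this limit is positive. Among the indices that occur in a dominant pair, choose $i$ with the largest $\lambda_i$.

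Use \eqref{projeq} with $b=b_i(z_i)$ from Lemma \ref{chart}(c). Its left-hand side is exactly zero. In the space $X$ we have $w_j(z_j)\to W_j$ and $\partial_bw_i(z_i)\to Z_i$. Since $L_{W_i}Z_i=0$, it follows that
\[
p\int v_i^{p-1}\phi\,v_j=p\int(\g_iW_i)^{p-1}\,\g_iZ_i\;\g_jW_j+o(\eta_{ij})=(\g_iZ_i,\g_jW_j)+o(\eta).
\]
Together with \eqref{rough}, this gives
\[
-\sum_{j\ne i}(\g_iZ_i,\g_jW_j)=O(\Gamma(u))+o(\eta).
\]
A pair that is not dominant contributes $o(\eta)$. For a dominant pair $\lambda_j\le\lambda_i$, so by Lemma \ref{sign} its contribution is positive and comparable to $\eta$. At least one such pair occurs. Hence $\eta\lesssim\Gamma(u)$.

Now \eqref{rough} gives $\|\rho\|\lesssim\zeta(\Gamma(u))$. Taking coordinate vectors $b$ in \eqref{projeq} gives $|c_i|\lesssim\Gamma(u)+\eta\lesssim\Gamma(u)$.

It remains to estimate $I(u)$. Expanding at $u$ and using \eqref{rough},
\[
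I(u)=I(\sigma)+(h,\rho)+O(\|\rho\|^2)=I(\sigma)+O(\Gamma(u)^2)+o(\eta).
\]
By \eqref{charteq}, $(v_i,v_j)=\int v_i^pv_j+o(\eta)$ for $i\ne j$. Expanding $\sigma^q$ at the largest $v_j$ gives
\[
\sigma^q=\sum_iv_i^q+q\sum_{i\ne j}v_i^pv_j+O\big(M_1^{p-1}M_2^2+M_1M_2^p\big).
\]
Therefore, by \eqref{small} and Lemma \ref{inter}, for large $k$,
\[
I(u)=\sum_iF_i(z_i)-\frac12\sum_{i\ne j}\int v_i^pv_j+o(\eta)+O(\Gamma(u)^2)\le\sum_iF_i(z_i)+O(\Gamma(u)^2).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{flow}}\label{secflow}
Here $s=1$, and $\|\cdot\|_{-1}$ is the norm of $\mathscr D^{-1}$. On this Hilbert space, let $\Phi(v)=\frac1{q'}\int|v|^{q'}$, with $\Phi=+\infty$ outside $L^{q'}$. This functional is convex and lower semicontinuous. Its subdifferential at $v=|u|^{p-1}u$ is $\{-\Delta_Gu\}$ if $u\in\mathscr D^1$, and is empty otherwise. The solution of \eqref{fde} is defined as the gradient flow of $\Phi$ starting from $u_0^p$.

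We use the following facts from \cite[Chapters III and IV]{Bz}. The flow exists, is unique, and is the limit of the implicit Euler scheme. For $t>0$, both $v$ and $\Phi(v)$ are locally Lipschitz, with right derivatives $\Delta_Gu$ and $-\|u\|^2$. Testing the Euler step $v-\epsilon\Delta_Gu=v_0\ge0$ with $u_-$ shows that the flow preserves nonnegativity.

\emph{Step 1: extinction.} Put $P=\int u^q$ and $D=\|v\|_{-1}^2$. Then
\[
P'=-q'\|u\|^2\le-C^{-1}P^{2/q},\qquad D'=-2P,\qquad P^2\le D\|u\|^2.
\]
The first relation gives a finite extinction time $T$. The three together show that $P/D^{q'/2}$ is nonincreasing on $(0,T)$. By \eqref{HLS} it is bounded below by a positive constant. Hence $-(D^{1-q'/2})'\approx1$, and
\[
\|v\|_{-1}\approx\|v\|_{q'}\approx(T-t)^{p/(p-1)}\qquad\text{as }t\uparrow T.
\]

\emph{Step 2: the rescaled flow.} Set
\[
\tau=\frac p{p-1}\log\frac T{T-t},\qquad\tilde u(\tau)=\Big(\frac{p-1}p(T-t)\Big)^{-\frac1{p-1}}u(t),\qquad\tilde v=\tilde u^p.
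\]
Then $\tilde v'=\Delta_G\tilde u+\tilde v$ and $\|\tilde v\|_{-1}\approx\|\tilde v\|_{q'}\approx1$. Write $\Gamma(\tau)=\Gamma(\tilde u(\tau))$ and $J=\Phi(\tilde v)-\frac12\|\tilde v\|_{-1}^2$. Direct computation gives
\[
\|\tilde v'\|_{-1}=\Gamma,\qquad J'=-\Gamma^2,\qquad J=I(\tilde u)-\tfrac12\Gamma^2.
\]
Since $J$ is bounded, it decreases to a limit $J_\infty$, and $\int^\infty\Gamma^2<\infty$. Monotonicity of $\partial\Phi$, applied to time translates of $\tilde v$, gives
\begin{equation}\label{growth}
\Gamma(\tau+\tau')\le e^{\tau'}\Gamma(\tau),\qquad\tau'\ge0.
\end{equation}
Thus $\Gamma(\tau)\to0$. Also, $\|\tilde u\|\le\Gamma+\|\tilde v\|_{-1}$ is bounded for large $\tau$.

\emph{Step 3: convergence.} Apply Theorem \ref{main} to $\tilde u(\tau)$. By \eqref{mainest},
\[
\sum_iI(W_i)=\frac1Q\|\tilde u\|^2+o(1)=I(\tilde u)+o(1)\to J_\infty.
\]
By Theorem \ref{main}(a), these sums take finitely many values. So they equal $J_\infty$ for large $\tau$. Now \eqref{mainen} gives
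\[
0\le H:=J-J_\infty\lesssim\Gamma^{1+\vartheta}.
\]
We may decrease $\vartheta$ so that $\vartheta<1$. If $H$ vanishes at some time, the flow is stationary from then on. Otherwise,
\[
-\big(H^{\vartheta/(1+\vartheta)}\big)'\gtrsim\Gamma,\qquad-H'\gtrsim H^{2/(1+\vartheta)}.
\]
Consequently
\[
\int_\tau^\infty\Gamma\lesssim H(\tau)^{\vartheta/(1+\vartheta)}\lesssim\tau^{-\kappa},\qquad\kappa=\frac\vartheta{1-\vartheta}.
\]
So $\tilde v$ converges in $\mathscr D^{-1}$, at the rate $\tau^{-\kappa}$, to a nonzero limit $v_\infty$. By \eqref{growth} we also have $\Gamma(\tau)\lesssim\tau^{-\kappa}$. Since $\|\tilde u-K\tilde v\|=\Gamma$, the function $\tilde u$ converges to $W=(-\Delta_G)^{-1}v_\infty$ at the same rate. This limit is a bubble.

If $W$ is integrable, then $F$ is constant in the chart of a minimal slice. Proposition \ref{decouple} with $m=1$ gives $H\lesssim\Gamma^2$. The same argument then yields exponential decay in $\tau$.\qed

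\section{Proofs of Theorems \ref{sharp} and \ref{example}}
We first show that no other sum of bubbles approximates $u$ to a better order.

\begin{lemma}\label{lower}
In the setting of Section \ref{setting},
\[
\|\rho\|+\sum_i\dist(z_i,\{c_i=0\})\lesssim\dist(u,\mathscr M).
\]
\end{lemma}

\begin{proof}
Let $S=\sum_jV_j$ be any sequence of sums of bubbles with $\|u-S\|\to0$. Inner products of bubbles are positive, so the number and the energies of the $V_j$ are bounded. By Theorem \ref{main}(a), along a subsequence there are $\mathfrak h_j\in\GG$ such that each $\mathfrak h_j^{-1}V_j$ converges to a bubble. We may assume that each $\g_i^{-1}\mathfrak h_j$ either converges or leaves every compact set.

For each $j$, convergence occurs for at most one $i$, because $\eta\to0$. It occurs for at least one $i$, since otherwise $0\le\mathfrak h_j^{-1}V_j\le\mathfrak h_j^{-1}S\rightharpoonup0$. The weak limit of $\g_i^{-1}S$ expresses $W_i$ as a sum of bubbles, one for each $j$ associated with $i$. A sum of two or more bubbles is not a bubble, because $(\alpha+\beta)^p>\alpha^p+\beta^p$ for $\alpha,\beta>0$, and $\kk>0$.

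After relabelling, $S$ therefore has $m$ terms and $\g_i^{-1}V_i\to W_i$. By \eqref{inchart}, $V_i=\g_iw_i(z_i')$ with $c_i(z_i')=0$ and $z_i'\to0$. From \eqref{orth},
\[
\int(u-S)\chi_i=z_i-z_i'+O\Big(\eta\sum_j|z_j-z_j'|\Big).
\]
Hence $\sum_i|z_i-z_i'|\lesssim\|u-S\|$, and then $\|\rho\|\lesssim\|u-S\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
The upper bound is \eqref{mainest}. We prove the lower bound.

\emph{Case \textup{(ii)}.} Given $t_k\to0$, choose $\nu$ and $z_k$ attaining $\Theta(t_k)$. Along a subsequence, $\nu$ is fixed and $z_k\to z^*\in\mathcal Z^\nu$. The positive functions $u_k=w^\nu(z_k)$ satisfy $\|u_k\|^2\le E$ and $\Gamma(u_k)\le Ct_k$, with $C$ depending only on the charts. Lemma \ref{lower}, applied at $w^\nu(z^*)$, gives $\dist(u_k,\mathscr M)\gtrsim\Theta(t_k)\approx t_k^\theta$.

\emph{Case \textup{(i)} with $Q<6s$.} For a bubble $W$ and small $t>0$, we have $\Gamma(tW)\le t\|W\|=\dist(tW,\mathscr M)$.

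\emph{Case \textup{(i)} with $Q\ge6s$.} As in \cite{DSW,CFL}, we solve a projected equation near two distant bubbles. Let $W_1=W_2$ have energy $E_0$. Take $\g_1=\mathrm{id}$ and $\g_2=\g_{1,y}$ with $|y|\to\infty$, so that $\eta=(2+|y|)^{-a}$. Take $z_1=z_2=0$.

By Lemma \ref{linear} and the Fredholm alternative, the linear part of
\[
L_\sigma\rho-\sum_iK(\gamma_i\cdot\chi_i)=Kf+KN(\rho),\qquad\int\rho\chi_i=0,
\]
has a uniformly bounded inverse. On the ball of radius $r\le1$, the map $KN$ has Lipschitz constant $O(r^{\min\{p-1,1\}})$. The contraction principle and \eqref{errors} give a solution with $\|\rho\|+\sum_i|\gamma_i|\lesssim\zeta(\eta)$. The function $u=\sigma+\rho$ satisfies
\begin{equation}\label{projected}
u=K(u_+^p)+\sum_iK(\gamma_i\cdot\chi_i).
\end{equation}
In \eqref{projeq} we now have $c_i=0$ and $(h,\phi)=b\cdot\gamma_i+o(\eta)$. Hence $|\gamma_i|\lesssim\eta$ and $\Gamma(u)\lesssim\eta$.

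Since $\int_{B_1}(\g_i^{-1}u)_+^p\gtrsim1$, we have $K(u_+^p)\gtrsim U_1+U_2$. The last term of \eqref{projected} is $O(\eta)(U_1+U_2)$. Thus $u>0$. Also $\|u\|^2\to2E_0<E$.

On $B_{|y|/2}$ we have $f\gtrsim\eta U^{p-1}$. Restrict the double integral $\int fKf$ to pairs of points in the same dyadic annulus of this ball. This gives
\[
\|Kf\|^2\gtrsim\eta^2\sum_{1\le2^j\le|y|/4}2^{j(Q-6s)}\approx\zeta(\eta)^2.
\]
On the other hand, $\|Kf\|=\Gamma(\sigma)\le\Gamma(u)+C\|\rho\|$, and $\eta=o(\zeta(\eta))$. By Lemma \ref{lower},
\[
\dist(u,\mathscr M)\gtrsim\|\rho\|\gtrsim\zeta(\eta).
\]
Since $\eta$ takes all small positive values, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
We continue a local minimizer of the Sobolev quotient along a family of kernels until it must disappear. Let $A=\operatorname{diag}(L,L^{-1},1,\dots,1)$ with $L>1$. For $0\le t\le\frac12$, let $K_t$ have Fourier multiplier
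\[
m_t(\xi)=t|\xi|^{-2s}+|A\xi|^{-2s}.
\]
Up to a positive constant, its kernel is the one in the statement. Its space is $\dot H^s$, with $\|u\|_{(t)}^2=\int|\hat u|^2/m_t$. Let $S$ be the best constant in $S\|u\|_q^2\le\|u\|_{\dot H^s}^2$, and let $\Lambda=L^{2s}$. The operator $K_t:L^{q'}\to L^q$ has norm at most $(1+t)/S$. So, for $t'\le t$,
\begin{equation}\label{compare}
\tfrac23S\|u\|_q^2\le\|u\|_{(t)}^2\le\|u\|_{(t')}^2\le e^{\Lambda(t-t')}\|u\|_{(t)}^2.
\end{equation}

The critical points of $\|u\|_{(t)}^2$ on $\mathbb S=\{u\in\dot H^s:\|u_+\|_q=1\}$ are the normalized bubbles $W/\|W\|_q$. We call the critical value the \emph{level} of $W$. Note that $L_WW=(1-p)W$. We call $W$ \emph{stable} if $L_W$ has exactly one negative eigenvalue, counted with multiplicity. Local minimizers on $\mathbb S$ are stable.

\emph{Step 1: a minimization principle.} Let $\mathcal C\subset\mathbb S$ be a $\GG$-invariant set of positive functions, compact modulo $\GG$. Put $\mathcal O_\delta=\{u\in\mathbb S:\dist_{L^q}(u,\mathcal C)\le\delta\}$. Suppose that
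\[
y=\inf_{\mathcal O_\delta}\|u\|_{(t)}^2\le y_1
\]
has a minimizing sequence $u_k$ in $\mathcal O_{\delta/2}$. We claim that $K_t$ has a stable bubble of level $y$, provided that $\delta$ is small in terms of $n$, $s$ and $y_1$.

After applying elements of $\GG$ and passing to a subsequence, $u_k\to v$ weakly and almost everywhere, with
\[
\dist_{L^q}(v,\mathcal C)\le\delta/2,\qquad\epsilon:=\lim\|u_k-v\|_q\le\delta.
\]
The Brezis--Lieb lemma \cite{BL} gives $1-\epsilon^q\le\|v_+\|_q^q\le1$. Thus $v/\|v_+\|_q\in\mathcal O_\delta$, and
\[
y=\|v\|_{(t)}^2+\lim\|u_k-v\|_{(t)}^2\ge y(1-\epsilon^q)+\tfrac23S\epsilon^2.
\]
Since $q>2$, this forces $\epsilon=0$. So $v\in\mathcal O_{\delta/2}$ is a local minimizer.

\emph{Step 2: the starting point.} Let $t=\frac12$, and let $\mathcal C$ be the set of positive normalized extremals for $S$. It is a single $\GG$-orbit by Lieb's theorem \cite{Lieb}, and $\|u\|_{(1/2)}^2<2S$ on it. Fix a small $\delta$. Let $L\to\infty$, and take any $u_L\in\mathcal O_\delta$ with $\|u_L\|_{(1/2)}^2\le2S$.

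Splitting $\hat u_L$ in proportion to the two terms of $m_{1/2}$ gives $u_L=v_L+v_L'$, with
\[
\|u_L\|_{(1/2)}^2=2\|v_L\|_{\dot H^s}^2+\int|A\xi|^{2s}|\widehat{v_L'}|^2.
\]
For any ball $B$, the Cauchy--Schwarz inequality gives
\[
\Big(\int_B|v_L'|\Big)^2\lesssim\iint_{B\times B}|A^{-1}(x-x')|^{-a}\,dx\,dx'\to0.
\]
The limit holds because $|A^{-1}x|^{-a}$ tends to $0$ almost everywhere and is bounded in weak $L^{n/a}$.

After applying elements of $\GG$ and passing to a subsequence, we thus have $v_L\rightharpoonup v$ in $\dot H^s$, $u_L\to v$ almost everywhere, and $\epsilon:=\lim\|u_L-v\|_q\le2\delta$. Apply the Sobolev inequality to $v$, $v_L-v$ and $v_L'$, and use $2\alpha^2+\beta^2\ge\frac23(\alpha+\beta)^2$. We get
\[
2S\ge\lim\|u_L\|_{(1/2)}^2\ge2\|v\|_{\dot H^s}^2+\tfrac23S\epsilon^2\ge2S(1-\epsilon^q)+\tfrac23S\epsilon^2.
\]
Hence $\epsilon=0$, $v\in\mathcal C$ and $\|u_L\|_{(1/2)}^2\to2S$. For large $L$, Step 1 therefore gives a stable bubble of $K_{1/2}$ with level in $[\frac32S,2S]$. Fix such an $L$.

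\emph{Step 3: the last parameter.} Let $\mathcal T$ be the set of $t\in[0,\frac12]$ for which $K_t$ has a stable bubble with level in $[\frac32S,\,2Se^{\Lambda(1/2-t)}]$. Then $\frac12\in\mathcal T$. By Chen, Li and Ou \cite{CLO}, every bubble of $(-\Delta)^{-s}$ is a Sobolev extremal. After a linear change of variables, this says that all bubbles of $K_0$ have level $S$. So $0\notin\mathcal T$.

The set $\mathcal T$ is closed. Indeed, let $V_k$ be bubbles as in its definition, for parameters $t_k\to t$. They satisfy the hypotheses of Lemma \ref{struwe} for $K_t$, with $m\ge1$. If $m\ge2$, then for $\phi=\alpha_1\g_1W_1+\alpha_2\g_2W_2$,
\[
\|\phi\|_{(t_k)}^2-p\int V_k^{p-1}\phi^2\to(1-p)\sum_{i=1}^2\alpha_i^2\|W_i\|_{(t)}^2.
\]
This contradicts stability. So $m=1$, and the limit is a stable bubble with the limiting level. From now on let $t=\min\mathcal T>0$.

\emph{Step 4: conclusion.} Suppose that all bubbles of $K_t$ are integrable. Fix a level $y$ that shows $t\in\mathcal T$, and let $\mathcal C$ be the set of normalized stable bubbles of level $y$. It is compact modulo $\GG$, by Theorem \ref{main}(a).

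Near each such bubble $W$, the bubbles form a manifold $\{w(z)\}$ of dimension $\dim\ker L_W$, on which the level is constant. Its tangent space at $w(z)$ lies in $\ker L_{w(z)}$. By continuity of the spectrum these two spaces coincide, and $w(z)$ is stable with a uniform spectral gap.

We now argue as in \cite{BE}. Let $u\in\mathbb S$ be close to $\mathcal C$ in $\dot H^s$. Write $u=W/\|W\|_q+\phi$, where the first term is a nearest point of $\mathcal C$ for $\|\cdot\|_{(t)}$. Then $\phi\perp\ker L_W$, and the constraint gives $(\phi,W)_{(t)}=O(\|\phi\|_{(t)}^2)$. Consequently
\[
\|u\|_{(t)}^2-y=(L_W\phi,\phi)_{(t)}+o(\|\phi\|_{(t)}^2)\gtrsim\|\phi\|_{(t)}^2\gtrsim\dist_{L^q}(u,\mathcal C)^2.
\]
As $\delta\to0$, the elements of $\mathcal O_\delta$ with $\|u\|_{(t)}^2\le y+\delta^3$ approach $\mathcal C$ in $\dot H^s$, by weak convergence and convergence of the norms. So, for a small fixed $\delta$,
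\[
\|u\|_{(t)}^2\ge y\ \text{ on }\mathcal O_\delta,\qquad\|u\|_{(t)}^2\ge y+\delta^3\ \text{ on }\mathcal O_\delta\setminus\mathcal O_{\delta/2}.
\]
For $t'<t$ close to $t$, \eqref{compare} and Step 1 give a stable bubble of $K_{t'}$ with level in $[y,ye^{\Lambda(t-t')}]$. Then $t'\in\mathcal T$, which contradicts the minimality of $t$.
\end{proof}

\section{Appendix}
Here we prove the three lemmas deferred from Section 2.

\begin{proof}[Proof of Lemma \ref{struwe}]
For $f\ge0$, let $Mf$ be the Hardy--Littlewood maximal function, and put $\|f\|_*=\sup_{y,R}R^{-a/2}\int_{B_R(y)}f$. Following Hedberg \cite{He}, we split the kernel into dyadic annuli to get
\[
Kf\lesssim R^{2s}Mf+R^{-a/2}\|f\|_*\qquad\text{for all }R>0.
\]
Optimizing in $R$ gives $Kf\lesssim(Mf)^{1/p}\|f\|_*^{1-1/p}$. Hence $\|Kf\|_q\lesssim\|f\|_{q'}^{1/p}\|f\|_*^{1-1/p}$.

Take $f=(u_k)_+^p$. If $\|f\|_*\to0$, then $\|Kf\|^2=\int fKf\to0$, and so $u_k\to0$. Otherwise, along a subsequence there are $\g_1=\g_1^{(k)}$ with $\int_{B_1}(\g_1^{-1}u_k)_+^p\gtrsim1$. We may assume that $\g_1^{-1}u_k$ converges weakly, almost everywhere and in $L^p_{\rm loc}$. Its limit $W_1$ is then a bubble.

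Put $r_k=u_k-\g_1W_1$. For every $\epsilon>0$,
\[
|(\alpha+\beta)_+^p-\alpha_+^p-\beta_+^p|\le\epsilon|\alpha|^p+C_\epsilon|\beta|^p.
\]
As in \cite{BL}, dominated convergence then gives $(u_k)_+^p-(r_k)_+^p-(\g_1W_1)^p\to0$ in $L^{q'}$. Therefore
\[
\Gamma(r_k)\to0,\qquad\g_1^{-1}r_k\rightharpoonup0,\qquad\|r_k\|^2=\|u_k\|^2-\|W_1\|^2+o(1).
\]
Repeat the argument with $r_k$. By induction, each remainder tends weakly to $0$ after applying any earlier $\g_i^{-1}$. So each new $\g_j$ satisfies $\eta_{ij}\to0$ for $i<j$. The process stops, since the energies of bubbles are bounded below by a positive constant.
\end{proof}

\begin{proof}[Proof of Lemma \ref{decay}]
Let $|f|\le U^p=(1+|x|)^{-Q-2s}$. For large $|x|$, the ball $|y^{-1}x|<|x|/2$ contributes $O(|x|^{-Q})$ to $Kf(x)$. Outside this ball, $\kk(y^{-1}x)/\kk(x)$ is bounded. By homogeneity and continuity, this ratio tends to $1$ for each fixed $y$. Thus $Kf/\kk\to\int f$ at infinity, uniformly in $f$. The functions $Kf$ are also locally bounded and equicontinuous. The Arzel\`a--Ascoli theorem proves the first assertion.

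Let $W$ be a bubble and $V=W^{p-1}\in L^{Q/2s}$. For $Q/a<r<\infty$ and any $V'$, \eqref{HLS} gives
\begin{equation}\label{mult}
\|K(V'\phi)\|_r\le C_r\|V'\|_{Q/2s}\|\phi\|_r.
\end{equation}
Take $V'=V1_{\{W\notin[1/R,R]\}}$ with $R$ large. Then $\phi\mapsto K(V'\phi)$ is a contraction on both $L^q$ and $L^r$. The function $(V-V')W$ is bounded and vanishes outside a set of finite measure. So the Neumann series for
\[
W=K(V'W)+K((V-V')W)
\]
shows that $W\in L^r$ for all $r\in(Q/a,\infty)$. Since $p>Q/a$, we get $W^p\in L^1$. H\"older's inequality then shows that $W=K(W^p)$ is bounded.

Fix $r>pQ/2s$, and put $T(R)=\|W\|_{L^r(|x|>R)}$. For $|x|>2R$,
\[
W(x)\le C|x|^{-a}+K(VW1_{\{|y|>R\}})(x).
\]
By \eqref{mult}, $T(2R)\le CR^{Q/r-a}+o(1)T(R)$ as $R\to\infty$. Iteration gives $T(R)\lesssim R^{Q/r-a}$. Using H\"older's inequality on the ball $|y^{-1}x|<|x|/2$, we conclude that for large $|x|$,
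\[
W(x)\lesssim|x|^{-a}+|x|^{2s-pQ/r}\,T(|x|/2)^p\lesssim|x|^{-a}+|x|^{-Q}.
\]
Thus $W^p\in Y$ and $W\in X$. Since $W>0$ and $\ell(W)=\int W^p>0$, we have $W\approx U$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{inter}]
For $f\ge0$, the quantity $\|Kf\|^2=\int fKf$ is increasing in $f$. So for the first two estimates it suffices to consider $m=2$ and the region $\{U_2\le U_1\}$. By invariance we take $\g_1=\mathrm{id}$ and $\g_2=\g_{\mu,y}$. With $\langle y\rangle=1+|y|$,
\begin{equation}\label{explicit}
U_2(x)=\big(\mu^{-1/2}+\mu^{1/2}|y^{-1}x|\big)^{-a},\qquad R:=\eta^{-1/a}=\mu^{-1/2}+\mu^{1/2}\langle y\rangle.
\end{equation}
If $\mu\langle y\rangle>1$, let $\Omega_2$ be the part of the region inside $B_{\langle y\rangle/2}(y)$. Otherwise let $\Omega_2$ be empty. Let $\Omega_1$ be the rest of the region. By \eqref{explicit},
\begin{equation}\label{reg1}
M_1=U,\qquad M_2\lesssim\min\{\eta,U\}\qquad\text{on }\Omega_1.
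\end{equation}
If $\Omega_2$ is not empty, then $R\approx\mu^{1/2}\langle y\rangle$. With $r=\mu^{-1/2}\langle y\rangle$, we have on $\Omega_2$
\[
U_1\approx\langle y\rangle^{-a},\qquad U_2\lesssim\langle y\rangle^{-a}\min\{1,(r/|y^{-1}x|)^a\}.
\]
After applying $\g_{1/r,y}^{-1}$, this becomes
\begin{equation}\label{reg2}
\Omega_2\subset B_R,\qquad M_1\approx\eta^{1/2},\qquad M_2\lesssim\eta^{1/2}U\qquad\text{on }\Omega_2.
\end{equation}
Since $a\beta<Q<a(q-\beta)$, these bounds give
\[
\int_{\Omega_1\cup\Omega_2}M_1^{q-\beta}M_2^\beta\lesssim\eta^\beta\int U^{q-\beta}+\eta^{q/2}R^{Q-a\beta}\lesssim\eta^\beta.
\]

For the second estimate, note that $K(|x|^{-2s-a/2})\lesssim|x|^{-a/2}$ by homogeneity. Schur's test then gives Hardy's inequality $\|Kf\|^2\lesssim\int|x|^{2s}f^2$. Apply it to $f_l=M_1^{p-1}M_21_{\Omega_l}$, in the coordinates of \eqref{reg1} and \eqref{reg2} respectively:
\[
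\|Kf_1\|^2\lesssim\eta^2\int_{B_R}(1+|x|)^{-6s}+\int_{B_R^c}|x|^{-6s-2a},\qquad
\|Kf_2\|^2\lesssim\eta^p\int_{B_R}(1+|x|)^{6s-2Q}.
\]
Both are $O(\zeta(\eta)^2)$, because $\eta^2R^{Q-6s}=\eta^p$.

The first estimate with $\beta=1$ gives $\int U_1^pU_2\lesssim\eta_{12}$. By \eqref{explicit}, $U_2\ge\eta_{12}$ on $B_1$, which gives the reverse bound. Finally, if $\mu\le1$ and $|x|\le R'$, then
\[
R\le(2+R')\big(\mu^{-1/2}+\mu^{1/2}|y^{-1}x|\big).
\]
This is the last assertion.
\end{proof}

\end{document}
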